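\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}

\title{Rigid closed hyperbolic manifolds in every odd dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ham}{\mathbb{H}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\bs}{\backslash}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
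\numberwithin{equation}{subsection}

\begin{document}

\begin{abstract}
For every odd $n\geq 5$ we exhibit closed hyperbolic $n$-manifolds whose fundamental group $\Gamma$ satisfies $H^1(\Gamma,V)=0$ for \emph{every} finite dimensional representation $V$ of $\SO_0(n,1)$. In particular their flat conformal structure is rigid, and $\Gamma$ has no deformation in any Lie group containing $\SO_0(n,1)$. For odd $n\geq 9$, every closed arithmetic hyperbolic $n$-manifold without closed totally geodesic hypersurfaces is commensurable to such a manifold.

These results follow from a spectral gap, which we obtain by restricting to a form of $\Spin(5,1)$ that is compact at a finite place. The spectrum of this subgroup is controlled by quadratic base change and the Jacquet--Langlands correspondence.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{First cohomology of hyperbolic lattices}
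Let $M=\Gamma\bs\mathbf{H}^n$ be a closed orientable hyperbolic manifold of dimension $n\geq3$, and let $V$ be an irreducible finite dimensional representation of $\SO_0(n,1)$. Raghunathan \cite{Rag} proved that $H^1(\Gamma,V)=0$ unless $V$ is the space $V_l$ of harmonic polynomials of some degree $l\geq0$ on $\R^{n,1}$. The exceptions are the geometrically interesting cases. The group $H^1(\Gamma,V_0)$ gives the first Betti number. The group $H^1(\Gamma,V_1)=H^1(\Gamma,\R^{n,1})$ is the space of infinitesimal deformations of the flat conformal structure of $M$, and $H^1(\Gamma,V_2)$ plays the same role for its projective structure.

Totally geodesic hypersurfaces produce non-zero classes for every $l$, by work of Millson \cite{Mil76,Mil85} and Johnson--Millson \cite{JM}. The opposite question is less well understood. In which dimensions is there a closed hyperbolic manifold whose flat conformal structure is rigid? Can the groups $H^1(\Gamma,V_l)$ all vanish at once?

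In dimension $3$, conformally rigid manifolds were found by Kapovich \cite{Kap94} and Scannell \cite{Sca} using Dehn surgery, a tool with no hyperbolic analogue in higher dimensions; see the surveys \cite{Kap08,Porti}. In dimension $7$, Bergeron and Clozel \cite{BC17} proved a vanishing theorem for the first cohomology of the congruence lattices that come from triality. Outside these two dimensions we know of no earlier closed hyperbolic manifold with $H^1(\Gamma,\R^{n,1})=0$.

Say that $\Gamma$, or $M$, is \emph{totally rigid} if $H^1(\Gamma,V)=0$ for every finite dimensional continuous representation $V$ of $\SO_0(n,1)$. We show that totally rigid manifolds exist in every odd dimension $n\geq5$. We begin with an explicit family.

\medskip
\noindent
{\it Example.} Let $D$ be the quaternion algebra over $\Q$ with $i^2=-1$, $j^2=3$ and $ij=-ji$. Let $\cO=\Z+\Z i+\Z j+\Z ij$. For $m\geq3$ consider on $D^m$ the diagonal skew-Hermitian form
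\begin{equation}\label{example}
h=\langle\, j,\ 3i+j+ij,\ i,\ \ldots,\ i\,\rangle .
\end{equation}
Its isometry group over $\R$ is $\mathrm{O}(n,1)$, where $n=2m-1$. Let $\Gamma(N)$ be the group of isometries $g\in\GL_m(\cO)$ of $h$ that lie in $\SO_0(n,1)$ and satisfy $g\equiv1 \bmod N$.

\begin{thm}\label{T:explicit}
Let $n\geq5$ be odd and let $N\geq4$ be prime to $3$. Then $\Gamma(N)\bs\mathbf{H}^n$ is a totally rigid closed hyperbolic manifold. Its injectivity radius tends to infinity with $N$.
\end{thm}

\begin{cor}\label{C:rigid}
Let $\Gamma$ be one of these groups. For every continuous homomorphism $r$ from $\SO_0(n,1)$ to a Lie group, $r|_\Gamma$ is locally rigid. In particular $\Gamma$ is locally rigid in $\SO(n+1,1)$, $\SO(n,2)$, $\mathrm{SU}(n,1)$ and $\SL_{n+1}(\R)$. The flat conformal structure and the projective structure of $\Gamma\bs\mathbf{H}^n$ have no non-trivial deformations.
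\end{cor}

\subsection{Commensurability classes}
For odd $n\geq9$, an arithmetic lattice of $\SO(n,1)$ comes either from a quadratic form or from a skew-Hermitian form over a quaternion division algebra, see \cite{LM}. Manifolds of the first kind contain immersed totally geodesic hypersurfaces. We find totally rigid manifolds in every commensurability class of the second kind.

\begin{thm}\label{T:classes}
\begin{enumerate}
\item For every odd $n\geq5$, totally rigid closed hyperbolic $n$-manifolds occur in infinitely many commensurability classes.
\item Let $n\geq9$ be odd, and let $M$ be a closed arithmetic hyperbolic $n$-manifold with no closed immersed totally geodesic hypersurface. Then $M$ is commensurable to totally rigid manifolds of arbitrarily large injectivity radius.
\end{enumerate}
\end{thm}

Total rigidity does not pass to all finite covers. Indeed, Li--Millson \cite{LM} and Raghunathan--Venkataramana \cite{RV} proved that these same lattices have congruence subgroups with positive first Betti number.

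\subsection{A spectral gap}
The unitary representations of $\Spin(n,1)$ that contribute to first cohomology have matrix coefficients of size $e^{-t}$ at distance $t$, whatever $n$ and $V$ are. It is therefore enough to beat this rate. Let $\G$ be the spin group of a skew-Hermitian form as above, defined over a totally real field $k$. We look for a $k$-subgroup $\bS\subset\G$ which is $\Spin(5,1)$ at the distinguished real place and is \emph{compact} at some finite place $v$. We call a level $K$ \emph{adapted} if it contains $\bS(k_v)$; see Definition \ref{D:core} for the precise conditions.

\begin{thm}\label{T:gap}
Let $\Gamma_K\subset\Spin(n,1)$ be a congruence lattice of adapted level. Let $\pi$ be a non-trivial irreducible subrepresentation of $L^2(\Gamma_K\bs\Spin(n,1))$. If $F,F'\in\pi$ are finite under a maximal compact subgroup, then
\begin{equation}\label{gap}
|\langle\pi(a_t)F,F'\rangle|\ll (1+t)\,e^{-\frac{13}{11}t}\qquad(t\geq0).
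\end{equation}
\end{thm}

Here $a_t$ is the translation of length $t$ along a geodesic through the base point. The proof uses the restriction method of Burger and Sarnak \cite{BS}, run with Hecke operators away from $v$ so that the level at $v$ never shrinks. This reduces us to automorphic forms on $\bS$ that are invariant under $\bS(k_v)$. Now $\bS$ is a form of $\SL_4$, and the condition at $v$ forces the non-constant forms to come from \emph{cusp} forms on $\GL_4$. Known bounds towards the Ramanujan conjecture then give \eqref{gap}.

The idea that a division algebra at one finite place excludes non-tempered cohomology comes from Clozel's work on Kottwitz's unitary Shimura varieties \cite{Cl93}, and our case $n=5$ is a direct analogue of it. The combination of the Burger--Sarnak method with base change for unitary groups of division algebras appears in \cite{Cl03} and \cite{BC05}. Our contribution is the choice of the subgroup $\bS$ together with the control of the level at $v$. This gives a vanishing theorem for the groups $\G$, whose rank over $k_v$ is arbitrarily large.

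\section{Representations of $\Spin(n,1)$}

In this section $G=\Spin(n,1)$ with $n\geq5$ odd, $K_\infty$ is a maximal compact subgroup, and $\rho_n=\frac{n-1}2$. We have $G=K_\infty\{a_t: t\geq0\}K_\infty$, and in these coordinates Haar measure has density $\sinh^{n-1}t$.

\subsection{Langlands parameters}\label{par:Langlands}
Let $I(\sigma,\nu)$ be the normalized principal series attached to an irreducible representation $\sigma$ of $\Spin(n-1)$ and to the character $a_t\mapsto e^{\nu t}$. An irreducible unitary representation $\pi$ of $G$ is either tempered or the Langlands quotient of some $I(\sigma,\nu)$ with $\mathrm{Re}\,\nu>0$. We put $\nu(\pi)=0$ in the first case and $\nu(\pi)=\mathrm{Re}\,\nu$ in the second. The trivial representation has $\nu(\pi)=\rho_n$. We use three standard facts.
\begin{itemize}
\item[(a)] For every $\varepsilon>0$, each $K_\infty$-finite matrix coefficient of $\pi$ is $O(e^{(\nu(\pi)-\rho_n+\varepsilon)t})$ on $K_\infty a_tK_\infty$.
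\item[(b)] If $\nu(\pi)>0$, then $\pi$ has a $K_\infty$-finite matrix coefficient $c$ such that $e^{(\rho_n-\nu(\pi))t}|c(a_t)|$ has a non-zero limit as $t\to+\infty$.
\item[(c)] If $H^1(\mathfrak g,K_\infty;\pi\otimes V)\neq0$ for some finite dimensional $V$, then $\nu(\pi)=\rho_n-1$.
\end{itemize}
For (a) and (b) see \cite[Ch.~IV]{BW}. Fact (c) is contained in the classification of Vogan and Zuckerman \cite[Theorems 5.5, 5.6 and 6.16]{VZ}. Namely, a unitary representation with cohomology is an $A_{\mathfrak q}(\lambda)$, where the Levi subalgebra of $\mathfrak q$ is the sum of a compact algebra and of $\mathfrak{so}(n-2r,1)$, with $0\leq r\leq\rho_n$. Its cohomology lies in degrees $r$ and $n-r$, and its Langlands parameter is $\rho_{n-2r}=\rho_n-r$.

We need a version of (a) with uniform constants. We get it by the tensor product trick used by Shalom in \cite[\S2]{Sha}. For a $K_\infty$-finite vector $x$, let $d(x)$ be the dimension of the span of $K_\infty x$.

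\begin{lem}\label{L:decay}
There is an absolute constant $C_0$ with the following property. Let $\varpi$ be a Hilbert sum of irreducible unitary representations $\tau$ of $\Spin(5,1)$ with $\nu(\tau)\leq\frac9{11}$. Then for all $K_\infty$-finite vectors $x,y$ and all $t\geq0$,
$$|\langle\varpi(a_t)x,y\rangle|\leq C_0\sqrt{d(x)d(y)}\,\|x\|\,\|y\|\,(1+t)e^{-\frac{13}{11}t}.$$
\end{lem}

\begin{proof}
Here $\rho_5=2$. Put $s=\frac{13}{11}$. Let $\pi_s$ be the spherical complementary series with $\nu(\pi_s)=s$, and let $\xi$ be a unit spherical vector. Then $\langle\pi_s(a_t)\xi,\xi\rangle$ is an average over $\theta$ of the numbers $(\cosh t+\cos\theta\,\sinh t)^{s-2}$. Since $s<2$, it is at least $e^{(s-2)t}=e^{-9t/11}$.

By (a), the product of a $K_\infty$-finite coefficient of $\tau$ and one of $\pi_s$ is $O(e^{(-2+\varepsilon)t})$ for every $\varepsilon>0$. Hence $\varpi\otimes\pi_s$ has a dense subspace whose coefficients lie in $L^{2+\varepsilon}$ for every $\varepsilon>0$. By Cowling--Haagerup--Howe \cite[Theorems 1 and 2]{CHH}, this implies
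$$|\langle\varpi(a_t)x,y\rangle|\,\langle\pi_s(a_t)\xi,\xi\rangle\leq\sqrt{d(x)d(y)}\,\|x\|\,\|y\|\,\Xi(a_t),$$
where Harish-Chandra's function satisfies $\Xi(a_t)\leq C_0(1+t)e^{-2t}$. Dividing by the spherical function gives the lemma.
\end{proof}

\section{Quaternionic lattices}

\subsection{Skew-Hermitian forms}\label{par:forms}
Let $k$ be a totally real field with adele ring $\A$. Let $D$ be a quaternion division algebra over $k$ that is split at every real place. Let $(W,h)$ be a non-degenerate skew-Hermitian space of rank $m\geq3$ over $D$. It has a diagonal form $\langle x_1,\ldots,x_m\rangle$, where the $x_l$ are pure quaternions. Its discriminant is
$$\delta(W)=x_1^2\cdots x_m^2\in k^\times/k^{\times2}.$$

At a place where $D$ splits, Morita equivalence turns $h$ into a quadratic form in $2m$ variables. At a real place, the binary form attached to $\langle x\rangle$ is indefinite if $x^2>0$. It is definite if $x^2<0$, and its sign is then determined by the component of the cone $\{x^2<0\}$ that contains $x$. We assume that $h$ has signature $(n,1)$ at one real place $u_0$, where $n=2m-1$, and that it is definite at the other real places.

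We recall two facts from \cite[Ch.~10, \S\S3--4]{Sch}.
\begin{itemize}
\item[(L)] Let $v$ be a finite place where $D$ ramifies. Non-degenerate forms over $D_v$ are classified by rank and discriminant. In rank at least $2$ every discriminant occurs. The form of rank $3$ and discriminant $1$ is anisotropic, and every form of rank at least $4$ is isotropic.
\item[(H)] A form of rank at least $3$ over $D$ is isotropic if it is isotropic at every place. At a split place this means that the quadratic form has Witt index at least $2$.
\end{itemize}

Let $\G=\Spin(W,h)$, a simply connected absolutely almost simple $k$-group, and let $G=\G(k_{u_0})=\Spin(n,1)$. An isotropic vector of $W$ would give a totally isotropic plane in $\R^{n,1}$. So $\G$ is anisotropic, \emph{even when $k=\Q$}. For every compact open subgroup $K\subset\G(\A_f)$, the group $\Gamma_K=\G(k)\cap K$ is therefore a cocompact lattice of $G$. By strong approximation, functions on $\Gamma_K\bs G$ are the same as functions on $\G(k)\bs\G(\A)$ that are invariant under $K$ and under the compact groups $\G(k_u)$, for $u\neq u_0$ real.

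\begin{defn}\label{D:core}
A \emph{core} of $W$ is a pair $(W_0,v)$ such that
\begin{enumerate}
\item $W_0\subset W$ is a non-degenerate subspace of rank $3$ with signature $(5,1)$ at $u_0$;
\item $v$ is a finite place where $D$ ramifies, and $\delta(W_0)$ is a square in $k_v$;
\item if $k=\Q$, then $\delta(W_0)=1$.
\end{enumerate}
Put $\bS=\Spin(W_0)\subset\G$. By (L), the group $\bS(k_v)$ is compact. A compact open subgroup $K\subset\G(\A_f)$ is \emph{adapted} if it contains $\bS(k_v)$ for some core.
\end{defn}

A compact subgroup of $\G(k_v)$ lies in a compact open one. So adapted subgroups exist as soon as $W$ has a core, and they may be taken arbitrarily small away from $v$.

\begin{lem}\label{L:core}
If $m\geq5$, then $W$ has a core.
\end{lem}

\begin{proof}
Let $v$ be a finite place where $D$ ramifies. Suppose first that $k\neq\Q$. Since $m-3\geq2$, (L) shows that $W\otimes k_v$ has a subspace of rank $3$ and discriminant $1$. Also $W\otimes k_{u_0}$ has a free submodule of rank $3$ and signature $(5,1)$. Both conditions on a triple of vectors are open, so weak approximation gives $W_0$.

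Now let $k=\Q$. In the same way we find a subspace $P$ of rank $2$ and signature $(3,1)$ whose discriminant $d$ is a non-square at every prime where $D$ ramifies. Then $d<0$ and $\Q(\sqrt d)$ embeds in $D$. Choose a pure quaternion $x$ with $x^2=d$. After replacing $x$ by $-x$ if necessary, $\langle x\rangle$ is positive definite.

The form $P^\perp\oplus\langle-x\rangle$ has rank $m-1\geq4$ and signature $(2m-4,2)$. It is isotropic at the ramified primes by (L). At the other primes it gives a quadratic form in at least $8$ variables, which has Witt index at least $2$. By (H) it is isotropic. Since $P^\perp$ is definite, it follows that $h(e,e)=x$ for some $e\in P^\perp$. The space $W_0=P\oplus eD$ has signature $(5,1)$ and discriminant $d^2=1$.
\end{proof}

\subsection{The group $\bS$}\label{par:S}
Fix a core $(W_0,v)$ until the end of Section \ref{S:restriction}. The group $\bS$ is simply connected of type $D_3=A_3$. It is the special unitary group of the Clifford algebra of $W_0$, an algebra of degree $4$ over the quadratic \'etale algebra $L=k[X]/(X^2-\delta(W_0))$; see \cite[\S15.D]{KMRT}. There are two cases.
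\begin{itemize}
\item[(I)] If $k=\Q$, then $L=\Q\times\Q$ and $\bS=\SL_1(A)$, where $A$ is central simple of degree $4$ over $\Q$. We put $\U=\GL_1(A)$.
\item[(II)] If $k\neq\Q$, then $\delta(W_0)$ is negative at the real places $u\neq u_0$, so $L$ is a field. We have $\bS=\mathrm{SU}(A,*)$, where $A$ is central simple of degree $4$ over $L$ and $*$ is an involution of the second kind. We put $\U=\mathrm{U}(A,*)$. For $u\neq u_0$ real, $\U(k_u)$ is the compact group $\mathrm U(4)$.
\end{itemize}
In both cases $u_0$ and $v$ split in $L$. Writing $\Ham$ for Hamilton's quaternions, we have
$$S:=\bS(k_{u_0})=\Spin(5,1)=\SL_2(\Ham),\qquad \U(k_{u_0})=\GL_2(\Ham)=\R_{>0}\times S.$$
Since $\bS(k_v)$ is compact, $\U(k_v)=\Delta^\times$ and $\bS(k_v)=\SL_1(\Delta)$ for a \emph{division} algebra $\Delta$ of degree $4$ over $k_v$. In particular $A$ is a division algebra.

\section{The spectrum in dimension five}

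The goal of this section and the next is the following bound, which is uniform in the level away from $v$.

\begin{prop}\label{P:five}
Let $K'\subset\bS(\A_f)$ be a compact open subgroup containing $\bS(k_v)$, and let $\Lambda=\bS(k)\cap K'$. Every non-trivial irreducible subrepresentation $\tau$ of $L^2(\Lambda\bs S)$ satisfies $\nu(\tau)\leq\frac9{11}$.
\end{prop}

We first pass from $\bS$ to $\U$. Let $Z$ be the compact space $\R_{>0}\U(k)\bs\U(\A)$ in case (I), and $\U(k)\bs\U(\A)$ in case (II).

\begin{lem}\label{L:extend}
For $\tau$ as in Proposition \ref{P:five}, there is an irreducible $\pi\subset L^2(Z)$ such that $\pi_{u_0}|_S\cong\tau$, the representation $\pi_v$ is one-dimensional, and $\pi_u$ is trivial for every real place $u\neq u_0$.
\end{lem}

\begin{proof}
The compact space $Y=\bS(k)\bs\bS(\A)$ embeds in $Z$, so the restriction map $C(Z)\to C(Y)$ is onto. Convolution with a test function maps $L^2(Z)$ continuously to $C(Z)$ and preserves each irreducible summand. Hence the smooth vectors of these summands span a dense subspace of $C(Z)$.

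Regard $\tau$ as a subspace of $L^2(Y)$, and let $p$ be the orthogonal projection onto it. By the above, there is an irreducible $\pi\subset L^2(Z)$ such that $\varphi\mapsto p(\varphi|_Y)$ is non-zero on the smooth vectors of $\pi$. This map is $S$-equivariant and $\pi_{u_0}|_S$ is irreducible, so $\pi_{u_0}|_S\cong\tau$. The map is also invariant under the compact group $\bS(k_v)$, so $\pi_v$ has a non-zero $\bS(k_v)$-fixed vector. Since $\bS(k_v)$ is normal in $\U(k_v)$ with abelian quotient, $\pi_v$ is one-dimensional.

In case (II) the same argument shows that $\pi_u$ is a power of the determinant for $u\neq u_0$ real. Let $\mathbf T=\U/\bS$. The compact group $\prod_{u\neq u_0\text{ real}}\mathbf T(k_u)$ embeds in $\mathbf T(k)\bs\mathbf T(\A)$, so each of its characters extends. After twisting $\pi$ by such an extension, all these $\pi_u$ are trivial.
\end{proof}

\subsection{The Jacquet--Langlands correspondence}\label{par:JL}
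Let $B$ be a central division algebra of degree $4$ over a number field $E$. We use the following results.
\begin{itemize}
\item[(JL)] (Badulescu--Renard \cite[Theorem 1.4 and \S4]{BR}.) The discrete spectrum of $\GL_1(B)$ has multiplicity one. For each of its members $\Pi$ there is a discrete automorphic representation $\Pi'$ of $\GL_4(\A_E)$ with $\mathrm{LJ}(\Pi'_w)=\pm\Pi_w$ at every place $w$. Here $\mathrm{LJ}$ is the following linear map of Grothendieck groups. A standard module $\delta_1\times\cdots\times\delta_r$, with the $\delta_l$ essentially square-integrable, is sent to $0$ unless the index of $B_w$ divides the size of every block. In the remaining case it is sent to $\pm\delta'_1\times\cdots\times\delta'_r$, where $\delta'_l$ is the local Jacquet--Langlands transfer of $\delta_l$.
\item[(MW)] (M\oe glin--Waldspurger \cite{MW}.) Such a $\Pi'$ is cuspidal, or one-dimensional, or a constituent of $\mu|\det|^{1/2}\times\mu|\det|^{-1/2}$ for a unitary cuspidal representation $\mu$ of $\GL_2(\A_E)$.
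\item[(R)] (Blomer--Brumley \cite[Theorem 1]{BB}.) If $\Pi'$ is unitary and cuspidal, then each $\Pi'_w$ is an irreducible standard module $\delta_1|\det|^{s_1}\times\cdots\times\delta_r|\det|^{s_r}$, with $\delta_l$ unitary, $s_l$ real and $|s_l|\leq\frac9{22}$.
\end{itemize}

\begin{lem}\label{L:JL}
Suppose that $B_w$ is a division algebra at a finite place $w$, and that $B_{w_0}=M_2(\Ham)$ at a real place $w_0$. Let $\Pi$ be a discrete automorphic representation of $\GL_1(B)$ with $\Pi_w$ one-dimensional, and let $\tau=\Pi_{w_0}|_{\SL_2(\Ham)}$. Then either $\tau$ is trivial or $\nu(\tau)\leq\frac9{11}$.
\end{lem}

\begin{proof}
Write $\Pi'_w$ as an integral combination of standard modules. They all have the same cuspidal support as $\Pi'_w$, and only the essentially square-integrable ones survive under $\mathrm{LJ}$. Characters of $B_w^\times$ correspond to twists of the Steinberg representation. So the cuspidal support of $\Pi'_w$ is
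$$\{\chi|\cdot|^{-3/2},\ \chi|\cdot|^{-1/2},\ \chi|\cdot|^{1/2},\ \chi|\cdot|^{3/2}\}$$
for a unitary character $\chi$. In the third case of (MW), the cuspidal support of $\mu_w$ would then be $\{\chi|\cdot|^{-1},\chi|\cdot|\}$. This is impossible, because the exponents of a unitary representation of $\GL_2(E_w)$ have absolute value at most $\frac12$.

If $\Pi'$ is one-dimensional, then so is $\Pi_{w_0}$, and $\tau$ is trivial. Suppose that $\Pi'$ is cuspidal. As $\mathrm{LJ}(\Pi'_{w_0})\neq0$, the standard module $\Pi'_{w_0}$ has two blocks of size $2$. Therefore
$$\Pi_{w_0}=\delta_1'\,\mathrm{Nrd}^{s_1}\times\delta_2'\,\mathrm{Nrd}^{s_2},\qquad |s_1|,|s_2|\leq\tfrac9{22},$$
where $\delta'_1,\delta'_2$ are irreducible unitary representations of $\Ham^\times$. In $\SL_2(\Ham)$ we have $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$, and the two entries have reduced norms $e^t$ and $e^{-t}$. So $\tau$ is an irreducible $I(\sigma,\nu)$ with $\mathrm{Re}\,\nu=s_1-s_2$. Hence $\nu(\tau)=|s_1-s_2|\leq\frac9{11}$.
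\end{proof}

In case (I), Proposition \ref{P:five} follows from Lemmas \ref{L:extend} and \ref{L:JL}, with $E=\Q$ and $B=A$. This is the only case needed for Theorem \ref{T:explicit}, Corollary \ref{C:rigid} and Theorem \ref{T:classes}(1).

\section{Base change in the case $k\neq\Q$}\label{S:BC}

Throughout this section we are in case (II). We have $\U\times_kL=\GL_1(A)$. Proposition \ref{P:five} follows from Lemma \ref{L:extend}, the next statement, and Lemma \ref{L:JL} with $E=L$ and $B=A$.

\begin{prop}\label{P:BC}
Let $\pi$ be as in Lemma \ref{L:extend}, and let $w\mid v$ and $w_0\mid u_0$ be places of $L$. There is a discrete automorphic representation $\Pi$ of $\GL_1(A)$ over $L$ such that $\Pi_w$ is one-dimensional and $\Pi_{w_0}\cong\pi_{u_0}$.
\end{prop}

For CM extensions, results of this kind are due to Clozel \cite{Cl91} and Clozel--Labesse \cite{CL}. Our extension $L/k$ is split at $u_0$, so we give the proof, following their method.

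Let $\theta$ be the Galois involution of $\mathrm{Res}_{L/k}\U$. Let $R$ be the regular representation on $L^2(Z)$, and $R_L$ the one on $L^2(\R_{>0}\U(L)\bs\U(\A_L))$. Both quotients are compact. We compare $\tr R(f)$ with the twisted trace $\tr(R_L(\phi)\theta)$.

\subsection{Test functions}\label{par:test}
Say that $f_u$ on $\U(k_u)$ and $\phi_u$ on $\U(L\otimes k_u)$ \emph{match} if the stable orbital integrals of $f_u$ and the stable twisted orbital integrals of $\phi_u$ correspond under the norm map, at all semisimple classes. We choose $f=\otimes f_u$ and $\phi=\otimes\phi_u$ matching at every place, using the following local results.
\begin{enumerate}
\item If $u$ splits in $L$, then $\phi'\otimes\phi''$ matches $\phi'*\phi''$ \cite[\S3.4]{Lab99}.
\item At almost all inert finite places, the units of the unramified Hecke algebras match \cite{Kot86b}.
\item At any inert finite place, every test function supported close enough to $1$ matches some $\phi_u$. This is descent to the centralizer $\U$ of $\theta$ \cite[\S\S3.1, 3.3]{Lab99}.
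\item At a real place $u\neq u_0$, the function $f_u=1$ on $\mathrm U(4)$ matches a multiple $\phi_u$ of Labesse's twisted Lefschetz function on $\GL_4(\mathbb C)$. The twisted orbital integrals of $\phi_u$ vanish at non-elliptic semisimple classes, and its $\kappa$-orbital integrals vanish for every non-trivial local character $\kappa$ \cite[\S A.1]{CL}.
\end{enumerate}
At $u_0$ we take $f_{u_0}=\phi'*\phi''$, with $\phi',\phi''\in C_c^\infty(\GL_2(\Ham))$ arbitrary. At the other real places we use (4). At a finite place $u$, we let $f_u$ be the idempotent of a compact open subgroup that fixes a non-zero vector of $\pi_u$. We take this subgroup hyperspecial at almost all places, and small enough for (3) at the remaining inert places. At $v$ we take it to contain $\SL_1(\Delta)$, which is possible because $\pi_v$ is trivial on that group. At the split finite places we put $\phi_u=f_u\otimes f_u$.

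\begin{lem}\label{L:identity}
There is a constant $c\neq0$, independent of $\phi'$ and $\phi''$, such that $\tr R(f)=c\cdot\tr(R_L(\phi)\theta)$.
\end{lem}

\begin{proof}
We recall the pre-stabilization of the two geometric sides, due to Kottwitz \cite[\S9]{Kot86a} and, for cyclic base change over any number field, to Labesse \cite[Ch.~4]{Lab99}. Only elliptic terms occur, since the quotients are compact. Let $\U^*$ be the quasi-split inner form of $\U$. There are non-zero constants $c_1,c_2$ such that
\begin{equation}\label{prestab}
\begin{split}
\tr R(f)&=c_1\sum_\gamma\sum_{\kappa\in\mathfrak K(\gamma)}\Phi^\kappa(\gamma,f),\\
\tr(R_L(\phi)\theta)&=c_2\sum_\gamma\sum_{\kappa\in\widetilde{\mathfrak K}(\gamma)}\Phi^\kappa(\gamma,\phi).
\end{split}
\end{equation}
Here $\gamma$ runs over the elliptic semisimple stable classes of $\U^*(k)$. Each $\Phi^\kappa$ is a product of local (twisted) $\kappa$-orbital integrals, and $\Phi^1$ is the product of the stable ones. Let $I$ be the centralizer of $\gamma$ and $I^{\rm ab}$ its maximal torus quotient. Then $\mathfrak K(\gamma)$ and $\widetilde{\mathfrak K}(\gamma)$ are the character groups of the kernels of the maps
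$$H^1(\A/k,I^{\rm ab})\to H^1(\A/k,\mathbf T),\qquad H^1(\A/k,I^{\rm ab})\to H^1(\A/k,\mathrm{Res}_{L/k}\mathbb G_m)=0.$$
This description uses that the derived groups are simply connected and that the two target tori satisfy the Hasse principle.

A class $\gamma$ contributes to either sum only if it comes from $\U(k_v)=\Delta^\times$. Its characteristic polynomial is then a power of an irreducible polynomial, so $E=L[\gamma]$ is a field. Let $E_0\subset E$ be the fixed field of the involution, so that $E=LE_0$. The group $I$ is the restriction of scalars of a unitary group for $E/E_0$. The first map above is therefore the norm map
$$\A_{E_0}^\times/E_0^\times N(\A_E^\times)\longrightarrow\A^\times/k^\times N(\A_L^\times).$$
By class field theory, this is the isomorphism $\mathrm{Gal}(E/E_0)\to\mathrm{Gal}(L/k)$. Hence $\mathfrak K(\gamma)$ is trivial, as observed by Kottwitz \cite{Kot92}, and $\widetilde{\mathfrak K}(\gamma)=\{1,\kappa\}$, where $\kappa$ is the quadratic character of $E/E_0$.

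Let $u\neq u_0$ be a real place. If $\gamma$ is not elliptic at $u$, then $\Phi^\kappa(\gamma,\phi)=0$ by \S\ref{par:test}(4). If $\gamma$ is elliptic at $u$, then the places of $E_0$ above $u$ are real and become complex in $E$. So $\kappa$ is non-trivial at $u$, and again $\Phi^\kappa(\gamma,\phi)=0$. Thus only the terms $\kappa=1$ remain in \eqref{prestab}. They agree because $f$ and $\phi$ match.
\end{proof}

\subsection{Proof of Proposition \ref{P:BC}}
By multiplicity one, only the $\theta$-stable constituents $\Pi$ of $R_L$ contribute to the twisted trace. The involution $\theta$ exchanges the two factors of $\U(L\otimes k_{u_0})=\U(k_{u_0})^2$. So the component of such a $\Pi$ above $u_0$ is $\Pi_{w_0}\boxtimes\Pi_{w_0}$. Its contribution is $b(\Pi)\tr\Pi_{w_0}(\phi'*\phi'')$, where $b(\Pi)$ is the twisted trace of $\phi$ away from $u_0$. Lemma \ref{L:identity} becomes
\begin{equation}\label{spectral}
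\sum_{\pi'}a(\pi')\tr\pi'_{u_0}(\phi'*\phi'')=c\sum_\Pi b(\Pi)\tr\Pi_{w_0}(\phi'*\phi'').
\end{equation}
Here $a(\pi')$ is the multiplicity of $\pi'$ in $R$ times $\prod_{u\neq u_0}\tr\pi'_u(f_u)$. By our choices, $a(\pi')\geq0$ for all $\pi'$, and $a(\pi)>0$.

Both sums in \eqref{spectral} converge absolutely and involve only unitary representations of $\GL_2(\Ham)$. By linear independence of characters \cite[Lemma 6.1]{LL}, each such representation has the same total coefficient on both sides. The coefficient of $\pi_{u_0}$ on the left is positive. So there is a $\Pi$ with $\Pi_{w_0}\cong\pi_{u_0}$ and $b(\Pi)\neq0$. By the choice of $\phi_v$, the representation $\Pi_w$ has a non-zero vector fixed by $\SL_1(\Delta)$. It is therefore one-dimensional. \qed

\section{Restriction with fixed level at $v$}\label{S:restriction}

We now prove Theorem \ref{T:gap}, following the method of \cite{BS}. Let $K$ be a compact open subgroup of $\G(\A_f)$ containing $\bS(k_v)$. Give $X=\G(k)\bs\G(\A)$ and $Y=\bS(k)\bs\bS(\A)$ their invariant probability measures. We choose the base point and the axis of $a_t$ in the copy of $\mathbf H^5\subset\mathbf H^n$ preserved by $S$. Then $K_\infty\cap S$ is a maximal compact subgroup of $S$, and $S$ and $G$ have the same one-parameter group $a_t$.

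\subsection{A Hecke operator}
Choose a finite place $q\neq v$ such that $\G(k_q)$ is non-compact and $K=K_q\times K^q$. Almost every place will do. Let $\mu_0$ be a symmetric, compactly supported, $K_q$-bi-invariant probability measure on $\G(k_q)$ whose support contains $1$ and generates $\G(k_q)$. Put $\mu=\mu_0*\mu_0$ and
$$T\Psi(x)=\int\Psi(xg)\,d\mu(g).$$
This operator acts on functions on $\Gamma_K\bs G$ and commutes with $G$.

\begin{lem}\label{L:equi}
If $\Psi\in C^\infty(\Gamma_K\bs G)$, then $T^r\Psi$ converges uniformly to $\int_X\Psi$ as $r\to\infty$.
\end{lem}

\begin{proof}
The operator $T$ is a positive self-adjoint contraction of $L^2(\Gamma_K\bs G)$. So $T^r$ converges strongly to the projection onto the $T$-fixed vectors. By strict convexity, a $T$-fixed vector is invariant under the support of $\mu$, hence under $\G(k_q)$. It is then constant, since $\G(k)\G(k_q)$ is dense in $\G(\A)$ by strong approximation. This gives convergence in $L^2$.

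The operator $T$ also commutes with the Lie algebra of $G$ and does not increase the supremum norm. So the functions $T^r\Psi$ are uniformly Lipschitz on the compact manifold $\Gamma_K\bs G$, and the convergence is uniform.
\end{proof}

\subsection{Proof of Theorem \ref{T:gap}}
The $K_\infty$-finite vectors $F,F'\in\pi$ are smooth, hence bounded. For $g\in\G(k_q)$ define a function on $Y$ by $F_g(y)=F(yg)$, and define $F'_g$ in the same way. These functions are invariant under the compact real factors of $\bS$ and under
$$K'_g=\bS(\A_f)\cap gKg^{-1}.$$
Because $q\neq v$, \emph{the group $K'_g$ contains $\bS(k_v)$ for every $g$}. So $F_g$ and $F'_g$ are functions on $\Lambda_g\bs S$, where $\Lambda_g=\bS(k)\cap K'_g$ is a lattice to which Proposition \ref{P:five} applies.

The map $F\mapsto F_g$ commutes with $S$. Thus $d(F_g)\leq d(F)$, and clearly $\|F_g\|_2\leq\|F\|_\infty$. Let $c_g$ and $c'_g$ be the means of $F_g$ and $F'_g$ on $Y$. Apply Lemma \ref{L:decay} to the orthogonal complement of the constants in $L^2(\Lambda_g\bs S)$. We get
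\begin{equation}\label{onY}
\left|\int_YF_g(ya_t)\overline{F'_g(y)}\,dy-c_g\overline{c'_g}\right|\leq C_1(1+t)e^{-\frac{13}{11}t},
\end{equation}
where $C_1=C_0\sqrt{d(F)d(F')}\,\|F\|_\infty\|F'\|_\infty$ does not depend on $g$ or $t$.

Now apply Lemma \ref{L:equi} to $\Psi_t(x)=F(xa_t)\overline{F'(x)}$, and integrate over $Y$. Since $a_t$ commutes with $g$, we obtain
\begin{equation}\label{limit}
\langle\pi(a_t)F,F'\rangle=\lim_{r\to\infty}\int_YT^r\Psi_t(y)\,dy=\lim_{r\to\infty}\int\left(\int_YF_g(ya_t)\overline{F'_g(y)}\,dy\right)d\mu^{*r}(g).
\end{equation}
The numbers $\int c_g\overline{c'_g}\,d\mu^{*r}(g)$ are bounded and do not depend on $t$. Let $b$ be the limit of a convergent subsequence. From \eqref{onY} and \eqref{limit} we get, for every $t\geq0$,
$$|\langle\pi(a_t)F,F'\rangle-b|\leq C_1(1+t)e^{-\frac{13}{11}t}.$$
The matrix coefficients of $\pi$ tend to $0$ at infinity by the Howe--Moore theorem. So $b=0$, and \eqref{gap} follows. \qed

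\section{Application to rigidity}

\begin{thm}\label{T:vanishing}
If $K$ is adapted, then $H^1(\Gamma_K,V)=0$ for every finite dimensional continuous representation $V$ of $G$.
\end{thm}

\begin{proof}
We may assume that $V$ is complex. By Matsushima's formula \cite[Ch.~VII]{BW}, $H^1(\Gamma_K,V)$ is a sum of groups $H^1(\mathfrak g,K_\infty;\pi\otimes V)$, where $\pi$ runs over the irreducible summands of $L^2(\Gamma_K\bs G)$. Suppose that one of these groups is non-zero. By \S\ref{par:Langlands}(c) we have $\nu(\pi)=\rho_n-1>0$, and in particular $\pi$ is non-trivial. By \S\ref{par:Langlands}(b), $\pi$ has a $K_\infty$-finite coefficient $c$ such that $e^t|c(a_t)|$ has a non-zero limit. Since $\frac{13}{11}>1$, this contradicts Theorem \ref{T:gap}.
\end{proof}

\subsection{}\label{par:descent}
Let $\overline\Gamma_K$ be the image of $\Gamma_K$ in $\SO_0(n,1)$. Inflation is injective on $H^1$, and in characteristic zero so is restriction to a subgroup of finite index. Hence, if $K$ is adapted, every lattice of $\SO_0(n,1)$ that contains $\overline\Gamma_K$ is totally rigid.

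A cocompact lattice has only finitely many conjugacy classes of translation length at most a given bound. Consider a sequence of normal subgroups of finite index such that each non-trivial element lies in only finitely many of them. These subgroups are then eventually torsion-free, and their injectivity radius tends to infinity.

\subsection{Proof of Theorem \ref{T:explicit}}
The first three coefficients of \eqref{example} have squares $3$, $-3$ and $-1$. A pure quaternion $\alpha i+\beta j+\gamma ij$ has negative square when $\alpha^2>3\beta^2+3\gamma^2$, so $i$ and $3i+j+ij$ lie in the same component of this cone. By \S\ref{par:forms}, $h$ has signature $(n,1)$. The span $W_0$ of the first three basis vectors has signature $(5,1)$ and discriminant $9$. The algebra $D$ ramifies at $3$, since $-1$ is not a square modulo $3$. So $(W_0,3)$ is a core.

The ring $\cO_3=\Z_3[i]\oplus\Z_3[i]j$ is the maximal order of $D_3$, with uniformizer $j$ and residue field $\mathbb F_9$. Normalize the valuation by $\val(j)=1$. We claim that for $y=(y_1,y_2,y_3)\in D_3^3$,
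\begin{equation}\label{valuation}
\val h(y,y)=\min(2\val y_1+1,\ 2\val y_2+1,\ 2\val y_3).
\end{equation}
Consider first the case $y_3=0$. After scaling we may assume that $\min(\val y_1,\val y_2)=0$. Write $y_l\equiv z_l \bmod j$ with $z_l\in\Z_3[i]$. Then
$$h(y,y)\equiv\left(\bar z_1^{\,2}+(1+i)\bar z_2^{\,2}\right)j \bmod 3.$$
The element $-(1+i)$ is not a square in $\mathbb F_9$, because its norm $2$ is not a square in $\mathbb F_3$. So $h(y,y)$ has valuation $1$, as claimed. In general the third term $\bar y_3\,i\,y_3$ has even valuation, so it cannot cancel the sum of the first two. This proves \eqref{valuation}.

It follows that $\cO_3^3=\{y\in D_3^3: h(y,y)\in\cO_3\}$. Therefore $\bS(\Q_3)$ preserves $\cO_3^3$, and hence $\cO_3^m$. Let $K(N)\subset\G(\A_f)$ be the subgroup that preserves $(\cO\otimes\widehat\Z)^m$ and acts trivially on it modulo $N$. If $3\nmid N$, then $K(N)$ contains $\bS(\Q_3)$, so it is adapted. The discrete group $\Gamma(N)$ contains $\overline\Gamma_{K(N)}$, and it is torsion-free by Minkowski's lemma. It is also normal in $\Gamma(1)$. The theorem now follows from \S\ref{par:descent}. \qed

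\subsection{Proof of Corollary \ref{C:rigid}}
The Lie algebra $\mathfrak l$ of the target of $r$ is a finite dimensional representation of $\SO_0(n,1)$. So $H^1(\Gamma,\mathfrak l)=0$. By Weil's criterion \cite{Weil}, every homomorphism close to $r|_\Gamma$ is conjugate to it by an element close to $1$. The statement on geometric structures follows from the Ehresmann--Thurston principle, see \cite{JM}. \qed

\subsection{Proof of Theorem \ref{T:classes}}
Suppose that $W$ has a core $(W_0,v)$. Choose a compact open subgroup $K_v\supset\bS(k_v)$. Away from $v$, choose a decreasing sequence of compact open subgroups $K^v_r$, normal in $K^v_1$, with trivial intersection. Each $K_vK^v_r$ is adapted. By \S\ref{par:descent}, these levels give totally rigid manifolds whose injectivity radius tends to infinity.

For (2), the hypothesis excludes the lattices defined by quadratic forms. So the commensurability class of $M$ is defined by a space $W$ as in \S\ref{par:forms}, of rank $m=\frac{n+1}2\geq5$. It has a core by Lemma \ref{L:core}.

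For (1), let $D$ be any indefinite quaternion division algebra over $\Q$. By weak approximation there are negative $d_1,d_2\in\Q$ such that $d_1$, $d_2$ and $d_1d_2$ are non-squares at every prime where $D$ ramifies. Choose pure quaternions $x_1,x_2,x_3$ with these three squares, with signs such that $\langle x_1,x_2\rangle$ is positive definite. Then $\langle x_1,x_2,x_3,x_1,\ldots,x_1\rangle$ has signature $(n,1)$, and its first three coordinates give a core.

The finite set of primes at which $\G$ is not quasi-split is a commensurability invariant. It contains the primes where $D$ ramifies, since $D$ is Brauer equivalent to a Tits algebra of $\G$. As $D$ varies, we therefore obtain infinitely many commensurability classes. \qed

\subsection{Comparison with other methods}
The work of Bergeron and Clozel \cite{BC13,BC17} on the spectrum of congruence hyperbolic manifolds rests on Arthur's endoscopic classification and applies at every level. The proof above does not use that classification. It gives the stronger gap \eqref{gap} at adapted levels only, and some restriction on the level is necessary by \cite{LM,RV}.

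The exact exponent in (R) is unimportant. Any uniform bound $\vartheta<\frac12$ in place of $\frac9{22}$ gives the rate $2-2\vartheta>1$ in Theorem \ref{T:gap}, which is all that Theorem \ref{T:vanishing} needs.

Finally, the method says nothing about even $n$. In that case all arithmetic lattices come from quadratic forms. A quadratic form in six variables is isotropic at every finite place, so there is no analogue of the subgroup $\bS$.

\end{document}
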